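\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\subjclass[2020]{14P05, 14P25, 14R10, 14E07, 57R40}
\keywords{real algebraic embedding; birational diffeomorphism; rectifiability; knot; Abhyankar--Moh}
\title{Algebraic models of knots in real affine space}
\author{Claude}
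\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the biregular embeddings of a compact nonsingular real algebraic set into $\R^n$, in every codimension at least two, up to birational diffeomorphisms of $\R^n$. The classification coincides with the smooth one. In particular, a biregular isomorphism between two such subsets extends to a birational diffeomorphism as soon as it extends to a diffeomorphism. We also prove that rational smooth embeddings of the line into $\R^3$ are classified by their knot types, so that the unknotted ones are rectifiable. Both statements fail in codimension one.
\end{abstract}
\maketitle

\section*{Introduction}

The classification of smooth embeddings up to diffeomorphisms of $\R^n$ is the subject of knot theory. Its polynomial counterpart is understood in few cases. Over $\C$, the line has only one embedding into the plane, by the theorem of Abhyankar--Moh and Suzuki \cite{AM,Su}. A smooth affine variety of dimension $d$ has only one embedding into $\C^n$ for $n\geq 2d+2$, by results of Kaliman, Nori and Srinivas \cite{Ka,Sr}. Abhyankar conjectured that uniqueness fails for the line in three-space, and Shastri \cite{Sh} proposed real polynomial knots as candidates.

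Real algebraic geometry has its own version of the problem. An \emph{algebraic embedding} of a real algebraic set $X$ into $\R^n$ is a biregular isomorphism onto an algebraic subset. A \emph{birational diffeomorphism} of $\R^n$ is a bijection which, together with its inverse, is given by rational functions whose denominators have no real zeros. Two embeddings $f,g$ are \emph{equivalent} if $g=\phi\circ f$ for a birational diffeomorphism $\phi$, and \emph{smoothly equivalent} if this holds for a diffeomorphism $\phi$. Dubouloz and Mangolte \cite{DM} compared the two relations for the line in the plane. They found non-equivalent algebraic embeddings, although there is only one smooth class, and detected them by the real Kodaira dimension of \cite{BD}.

We show that for compact sets, and for the line, this phenomenon is confined to codimension one.

\begin{thmA}
Let $X$ be a compact nonsingular real algebraic set of dimension $d\geq1$, and let $n\geq d+2$. Two algebraic embeddings of $X$ into $\R^n$ are equivalent if and only if they are smoothly equivalent. Moreover, every smooth embedding of $X$ into $\R^n$ is a $C^1$ limit of algebraic ones. Thus the algebraic and the smooth equivalence classes correspond bijectively.
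\end{thmA}

\begin{thmB}
Two algebraic embeddings of $\R$ into $\R^3$ are equivalent if and only if they are smoothly equivalent. In particular, an algebraic embedding of $\R$ into $\R^3$ is equivalent to a linear one if and only if it is unknotted.
\end{thmB}

The set $X$ need not be rational or irreducible. Theorem A covers algebraic knots and links of any genus in $\R^3$, surfaces in $\R^4$, and knotted spheres in all dimensions. The bound on $n$ cannot be lowered (Remark \ref{rem:sharp}). As an application, rational surfaces in $\R^n$, $n\geq4$, are classified by their smooth position (Corollary \ref{cor:rational}). This extends to embedded surfaces the uniqueness of rational models due to Biswas and Huisman \cite{BH}.

The closest earlier result that we know is due to Jelonek and Kucharz \cite{JK}: all algebraic embeddings of a nonsingular $X$, compact or not, are equivalent when $n\geq4d+2$. In the Nash category, Jelonek \cite{Je} proved uniqueness for $n\geq 2d+2$. No knotting occurs in these ranges. Over $\C$, Mella and Polastri \cite{MP} proved that birational embeddings of codimension at least two are equivalent under the Cremona group, with no control on base points. Theorem A says exactly when a real Cremona equivalence can be chosen biregular on all of $\R^n$. For the approximation of submanifolds by algebraic sets when no algebraic structure is fixed in advance, see \cite{AK,Ba}.

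As in \cite{Ka,MP,Sr}, we change one coordinate at a time. The main obstacle comes from pairs of conjugate imaginary points which become real under a projection. Smooth approximation gives no control on them, and for curves they carry the signs used by Viro \cite{Vi} to define an invariant of rigid isotopy. We view $\R^n$ as a family of planes over $\R^{n-2}$, each meeting the complexification of $X$ in a finite set. In planes containing no point of $X$, these sets can be sent to infinity by a birational diffeomorphism, so only a compact family of planes matters. Over this family, small deformations are induced exactly by shears. This step is an algebraic relative of the parametric transitivity theorem of \cite{KR} and of Quillen's patching \cite{Qu}. Finally, Runge's theorem lets us push the imaginary singularities out of the compact family.

Section 1 fixes notation and contains two elementary lemmas. In Section 2 we attach an equivalence class to a map which is an embedding over a compact family of planes, and show that it is invariant under deformation. Section 3 contains the proof of Theorem A and its applications. Theorem B is proved in Section 4, which uses only \S1.1.

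\section{Preliminaries}

\subsection{Algebraic embeddings and models}

We follow the terminology of \cite{BCR}. Let $X$ be a nonsingular real algebraic set and $\cR$ its ring of regular functions. We identify regular maps $X\to\R^k$ with elements $x\in\cR^k$. The algebra $\R[x]\subset\cR$ is the coordinate ring of the Zariski closure of $x(X)$ in $\mathbb A^k_\R$. We write $x\sim x'$ if $x'=\phi\circ x$ for a birational diffeomorphism $\phi$. When only the equivalence class matters, we make linear changes of coordinates freely.

A \emph{model} is a finitely generated subalgebra $A\subset\cR$ containing the coordinates of an algebraic embedding of $X$ into some $\R^k$. Then $\cR$ is the localization of $A$ at the elements without zeros on $X$. The real points of $\operatorname{Spec}A$ are the points of $X$, and they are smooth and Zariski dense. A map $x\in\cR^n$ is an algebraic embedding if and only if some model consists of functions $\theta\circ x$ with $\theta$ regular on $\R^n$. Indeed, each real point of the closure of $x(X)$ then determines a real point of the model, and this gives a regular inverse of $x$.

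\begin{lem}\label{lem:move}
Let $p\in\cR^{n-1}$, $v\in\cR$, and let $H$ be the Zariski closure of $p(X)$. Let $a,b$ be rational functions on $H$ which are regular at every real point of $H$, with $a>0$ at these points. Then $(p,v)\sim(p,av+b)$.
\end{lem}

\begin{proof}
Write $b=b_1/b_2$, with polynomials $b_i$ and $b_2$ nowhere zero on $H(\R)$. Let $\sigma$ be the sum of the squares of generators of the ideal of $H$. Then $b_1b_2/(b_2^2+\sigma)$ is regular on $\R^{n-1}$ and extends $b$. Extend $a$ in the same way. Continuous semialgebraic functions on closed sets have polynomial growth, so adding $C\sigma(y)(1+|y|^2)^k$ with large $C,k$ makes this extension positive. Now $(y,t)\mapsto(y,a(y)t+b(y))$ is a birational diffeomorphism.
\end{proof}

\subsection{Finite projections}

Until the end of Section 3, $X$ is compact and $m=n-2\geq\dim X\geq 1$. A closed subvariety of a model which does not meet $X$ is nowhere dense, hence has dimension at most $m-1$.

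We call $\beta\in\cR^m$ \emph{finite} if the integral closure $A_\beta$ of $\R[\beta]$ in $\cR$ contains a model. By finiteness of normalization, $A_\beta$ is then itself a model, finite over $\R[\beta]$. We denote by $X_\beta$ its set of complex points. The map $\beta:X_\beta\to\C^m$ is proper with finite fibers.

We write $h=O(\beta)$ if $|h|\leq C(1+|\beta|)$ on the complex points of a model containing $h$ and $\beta$. This does not depend on the model. It implies that $h$ is integral over $\R[\beta]$, since proper affine morphisms are finite. In particular, if $\beta$ is finite and $\beta=O(\beta')$, then $\beta'$ is finite and $A_\beta\subset A_{\beta'}$.

We say that $x\in\cR^n$ \emph{embeds} a subset $T\subset X_\beta$ if $X_\beta$ is smooth along $T$, the map $x$ is regular with injective differential at each point of $T$, and $x|_T$ is injective. If $T$ is compact, then $x$ embeds a neighborhood of $T$, and so does every holomorphic map which is close to $x$ on a slightly larger neighborhood. We refer to this fact as \emph{stability}.

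\subsection{Polynomial approximation along finite fibers}

\begin{lem}\label{lem:runge}
Let $S,S_0\subset\R^k\times\C$ be compact and invariant under conjugation. Assume that $S$ has finite fibers over $\R^k$ and that $S_0$ is convex. Let $\varphi:\R^k\times\C\to\R$ be continuous, invariant under conjugation, and zero near $S_0$. For every $\epsilon>0$ there is a real polynomial $b$ in $k+1$ variables with $|b-\varphi|<\epsilon$ on $S$ and $|b|+|db|<\epsilon$ on $S_0$.
\end{lem}

\begin{proof}
Fix $y_0\in\R^k$. Surround the fiber of $S_0$ over $y_0$ by a compact convex neighborhood, and the remaining points of the fiber of $S$ by small closed discs. Choose these pieces disjoint, with union $N$ invariant under conjugation. If they are small enough, then for $y$ near $y_0$ the fibers of $S$ and $S_0$ lie in the interiors of $N$ and of the first piece respectively. Moreover $\varphi(y,\cdot)$ is within $\epsilon/2$ of a real, invariant, locally constant function on $N$ which vanishes on the first piece.

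Cover the projection of $S\cup S_0$ by finitely many such neighborhoods, and take a smooth partition of unity $\theta_i$. Since $\C\setminus N$ is connected, Runge's theorem approximates the locally constant functions arbitrarily well by real polynomials $P_i$. Take $\sum\theta_i(y)P_i$, and replace each $\theta_i$ by a polynomial close to it in the $C^1$ sense.
\end{proof}

\section{Embeddings over a compact family of planes}

\subsection{Sending imaginary points to infinity}

Fix a finite $\beta$, and abbreviate $(\beta,u,v)$ to $(u,v)$. Let $P$ be the ring of regular functions on $\R^m$. It maps to $\cR$ through $\beta$. Put
\[
B=P\cdot A_\beta\subset\cR,\qquad E=\beta^{-1}(\R^m)\subset X_\beta .
\]
Elements of $B$ have polynomial growth on $E$, and the units of $B$ are the elements without zeros on $E$.

The letter $Z$ will denote an algebraic subset of $\R^m$ disjoint from $\beta(X)$, and $P_Z$ the ring of regular functions on $\R^m\setminus Z$. We say that $w\in\cR$ \emph{avoids} $Z$ if the Zariski closure of $(\beta,w)(X)$ has no real point over $Z$. By Lemma \ref{lem:move}, if $u$ avoids $Z$, then
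\begin{equation}\label{eq:move}
(u,v)\sim(u,av+b(u))\qquad\text{for } a\in P_Z,\ a>0,\ b\in P_Z[\xi].
\end{equation}
The same holds with $u$ and $v$ exchanged. We need two ways of avoiding $Z$.

\begin{itemize}
\item[(i)] If $w\in P_Z\cdot B$, then $w+c$ avoids $Z$ for some $c\in P_Z$. Indeed, choose $\gamma\in P$ with zero set $Z$ and $\gamma w\in B$, and put $W=w+\gamma^{-2}$. An integral equation for $(\gamma^2W-1)/\gamma=\gamma w$ shows that $\gamma$ is a unit of $P[W]$.
\item[(ii)] Let $q\in B$ have no zero on $X$. Then every real point of the closure of $(\beta,1/q)(X)$ has the form $(\beta(z),1/q(z))$ with $z\in E$ and $q(z)\neq0$. Indeed, an integral equation for $q$ gives $q\in P[1/q]$, and every real point of $P[q]$ lifts to $E$. In particular, $1/q$ avoids $Z$ if $q$ vanishes on $\beta^{-1}(Z)$.
\end{itemize}

\begin{prop}\label{prop:infinity}
Let $(u,v)$ be an algebraic embedding with $u\in B$ and $1/v\in B$. If $\gamma\in P$ is nonnegative and has no zero on $\beta(X)$, then $(u,v)\sim(u,v/\gamma)$.
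\end{prop}

\begin{proof}
We use induction on the dimension of the zero set $Z$ of $\gamma$. The case $Z=\emptyset$ is clear. Choose a positive $\lambda\in P$ with $|\lambda u/v|<1$ on $E$, and put $\ell_s=v+s\lambda u$ for $0<s<1$. Then $1/\ell_s\in B$, and $\ell_s$ has the same poles on $E$ as $v$.

Let $z\in E$ lie over $Z$ and not be a pole of $v$. The point $(u(z),v(z))$ is not real, because the real points of the closure of the embedded set $X$ lie over $\beta(X)$. So $\ell_s(z)$ is real for at most one $s$. The semialgebraic set of pairs $(\beta(z),s)$ obtained in this way has finite fibers over $Z$, so its dimension is at most $\dim Z$. Hence we can fix $s$ such that the points $\beta(z)\in Z$ at which $\ell=\ell_s$ takes a finite real value lie in an algebraic subset $Z_1\subset Z$ of smaller dimension.

Let $\gamma_1\in P$ be nonnegative with zero set $Z_1$. By induction,
\[
(u,v)\sim(u,\ell)\sim(u,\ell/\gamma_1).
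\]
By (ii), both $\ell/\gamma_1$ and $v/\gamma$ avoid $Z$. By (i), so does $u+c$ for some $c\in P_Z$. Since $v/\gamma=(\gamma_1/\gamma)(\ell/\gamma_1)-s\lambda u/\gamma$, three applications of \eqref{eq:move} give
\[
(u,\ell/\gamma_1)\sim(u+c,\ell/\gamma_1)\sim(u+c,v/\gamma)\sim(u,v/\gamma).\qedhere
\]
\end{proof}

\subsection{The class of a framed map}

\begin{defn}
A map $x=(\beta,u,v)\in\cR^m\times\cR^2$ is \emph{framed} if $\beta$ is finite and $x$ embeds the compact set $T_\beta=\beta^{-1}(\beta(X))\subset X_\beta$.
\end{defn}

A framed map need not be an algebraic embedding, since the closure of its image may have extra real points away from $\beta(X)$. Let $R$ be the ring of rational functions on $\R^m$ which are regular on $\beta(X)$. The ring $A_R=R\cdot A_\beta$ consists of the functions regular along $T_\beta$. If $x$ is framed, Nakayama's lemma gives $A_R=R[u,v]$. A \emph{shear over $R$} is a transformation
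\[
(u,v)\mapsto(u,v)+g(\ell(u,v))\,e,
\]
where $\ell$ is a real linear form, $e\in\ker\ell$ and $g\in R[\xi]$.

Let $x$ be framed. Choose a constant $L$ so large that $v+L$ has no zero on $T_\beta$. Then choose a polynomial $s$ in $\beta$, without zeros on $\beta(X)$, such that
\[
A_\beta[1/s]=\R[\beta,u,v][1/s]\qquad\text{and}\qquad s/(v+L)\in A_\beta .
\]
Put $v^\sharp=(v+L)/s^2-L$. Thus $1/(v^\sharp+L)\in A_\beta$. Multiplying $s$ by a polynomial approximation of $1/s$, we can make $v^\sharp$ arbitrarily $C^1$-close to $v$ on $X$.

\begin{prop}\label{prop:class}
The map $(\beta,u,v^\sharp)$ is an algebraic embedding, and its equivalence class $[x]$ depends only on $x$. Furthermore:

a) $[x]$ is unchanged by linear changes of $(u,v)$ and by shears over $R$.

b) Suppose that $x$ is an algebraic embedding, that $u\in A_\beta$, and that either $v\in A_\beta$ or $1/(v+L')\in A_\beta$ for a constant $L'$. Then $x\in[x]$.
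\end{prop}

\begin{proof}
Let $Z$ be such that $P_Z\cdot B=P_Z[u,v]$. Consider the pairs $(u+c,v+c')$ with $c,c'\in P_Z$ in which at least one entry avoids $Z$. Every element of $P_Z$, and hence of $A_\beta$, is a regular function of such a map, so these maps are algebraic embeddings. If one entry avoids $Z$, then by \eqref{eq:move} we may translate the other at will, and by (i) we may make it avoid $Z$ too. So all these pairs lie in one class $\{u,v\}_Z$. This class is symmetric in $u,v$, and by \eqref{eq:move} it is unchanged when $v$ is replaced by $av+b(u)$ as there. It is therefore unchanged by linear changes and by shears with coefficients in $P_Z$.

Now let $Z$ be the zero set of $s$. By (ii), $(v+L)/s^2$ avoids $Z$, so $(u,v^\sharp)\in\{u,v\}_Z$. Let $Z'\supset Z$ be the zero set of a nonnegative $\gamma\in P$. Choose a positive $a\in P_Z$ with $au\in B$. By Proposition \ref{prop:infinity},
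\[
\{u,v\}_Z\ni\Bigl(au,\frac{v+L}{s^2}\Bigr)\sim\Bigl(au,\frac{v+L}{s^2\gamma}\Bigr)\in\{u,v\}_{Z'}.
\]
Thus $[x]=\{u,v\}_{Z'}$ for all large $Z'$. This proves the first assertion and a).

In b) we have $1/(v+c)\in B$ for some $c\in P$; if $v\in A_\beta$, take $c>|v|$ on $E$. Proposition \ref{prop:infinity} gives $x\sim(u,(v+c)/s^2)\in\{u,v\}_Z$.
\end{proof}

\begin{lem}\label{lem:frame}
Let $(\beta_1,u_1,v)$ and $(\beta_2,u_2,v)$ be framed, with $u_i\in A_{\beta_i}$. If $(\beta_1,u_1)$ and $(\beta_2,u_2)$ differ by a polynomial automorphism of $\mathbb A^{n-1}_\R$, then $[\beta_1,u_1,v]=[\beta_2,u_2,v]$.
\end{lem}

\begin{proof}
We have $A_{\beta_1}=A_{\beta_2}$. Choose a common $L$, and polynomials $s_i$ in $\beta_i$ as above. Proposition \ref{prop:infinity}, applied over $\beta_2$, gives
\[
\Bigl(\beta_1,u_1,\frac{v+L}{s_1^2}\Bigr)\sim\Bigl(\beta_2,u_2,\frac{v+L}{s_1^2}\Bigr)\sim\Bigl(\beta_2,u_2,\frac{v+L}{s_1^2s_2^2}\Bigr).
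\]
The class of the last map is symmetric in the two indices.
\end{proof}

\subsection{Invariance under deformation}

Let $\Sigma_\beta\subset X_\beta$ be the closed set of points where the kernel of $d\beta$ on the Zariski tangent space has dimension at least two. Away from $\beta(\Sigma_\beta)$, the fibers of $\beta$ are curvilinear.

\begin{lem}\label{lem:shears}
Let $(\beta,u,v)$ be framed, and let $r$ be a real polynomial vanishing on $\beta(\Sigma_\beta)$. There is an integer $N$ such that, for all $h,h'\in A_R^2$ and all sufficiently small $t\in\R$, the pairs $(u,v)+th$ and $(u,v)+th+tr^Nh'$ are related by a sequence of shears over $R$.
\end{lem}

\begin{proof}
Fix $k$ generators of the $R$-module $A_R$, and represent pairs by vectors $y\in R^{2k}$. For a real linear form $\ell$ on $\R^2$, form a matrix with $k$ rows. Its columns are generators of the module of relations, together with vectors representing $1,\ell(y),\dots,\ell(y)^{k-1}$, chosen to depend polynomially on $y$. Every $k\times k$ minor $D$ satisfies
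\[
D(y)A_R\subset R[\ell(y)].
\]
At a prime where $\ell(y)$ generates the fiber of $A_R$, some minor is nonzero. Both facts remain true after base change. Let $\mathcal D$ be the set of products $D_1D_2$ of minors attached to two independent forms $\ell_1,\ell_2$.

Treat $t$ as a variable and put $R'=(1+tR[t])^{-1}R[t]$, so that $t$ lies in the Jacobson radical. For $y,y'\in R'^{2k}$, write $y\approx y'$ if the corresponding pairs are related by shears over $R'$.

\emph{Step 1: $y\approx y+t\Delta(y)\mu$ for $\Delta=D_1D_2\in\mathcal D$ and $\mu\in R'^{2k}$.} Write $\mu=\mu_1e_1+\mu_2e_2$ with $\ell_i(e_i)=0$. A shear takes $y$ to $y_1=y+t\Delta(y)\mu_1e_1$. Since $D_2(y_1)\in D_2(y)(1+tR')$, a second shear adds $t\Delta(y)\mu_2e_2$.

\emph{Step 2: let $\Delta_1,\dots,\Delta_l\in\mathcal D$ and $\mathfrak b=(\Delta_1(y),\dots,\Delta_l(y))$. If $y'-y\in t\mathfrak bR'^{2k}$, then $y\approx y'$.} We use induction on $l$, the case $l=0$ being trivial. We have $\Delta_i(y')\equiv\Delta_i(y)$ modulo $t\mathfrak b$, so Nakayama's lemma gives
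\[
\mathfrak b=(\Delta_1(y),\Delta_2(y'),\dots,\Delta_l(y')).
\]
Write $y'-y=t\Delta_1(y)\mu+t\nu$, where the entries of $\nu$ lie in $(\Delta_2(y'),\dots,\Delta_l(y'))$. Then $y\approx y'-t\nu$ by Step 1, and $y'-t\nu\approx y'$ by induction.

\emph{Step 3.} Let $y_0$ represent $(u,v)$, let $Y$ be a vector of $2k$ variables, and put $R''=(1+(Y))^{-1}R[Y]$. By Nakayama's lemma, the pair $y_0+Y$ generates $A_R\otimes R''$. At a prime of $R''$ not containing $r$, the geometric fiber is thus a finite curvilinear subscheme of the plane. Linear forms in all but finitely many directions embed it into a line. Hence some power $r^N$ lies in the ideal generated by finitely many $\Delta_i(y_0+Y)$.

Substitute for $Y$ a vector representing $th$, and apply Step 2. The finitely many denominators which occur lie in $1+tR[t]$. They have no zero on the compact set $\beta(X)$ when $t$ is a small real number, so we may specialize $t$.
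\end{proof}

We now get rid of $r$ by tilting the planes.

\begin{prop}\label{prop:deform}
Let $(\beta,u,v)$ be framed with $u=O(\beta)$, and let $h\in\cR$ be regular along $T_\beta$. Then $[\beta,u,v+th]=[\beta,u,v]$ for all small $t$. Consequently the class is constant along every segment of framed maps in which only $v$ varies.
\end{prop}

\begin{proof}
Choose a polynomial $s$ in $\beta$, without zeros on $\beta(X)$, such that $A_\beta[1/s]$ is smooth, equals $\R[\beta,u,v][1/s]$ and contains $h$. For $\eta\in\R^m$ put $\beta_\eta=\beta-u\eta$. Since $u=O(\beta)$, for $\eta$ in a small ball we have $\beta=O(\beta_\eta)$, and $s$ has no zero on $T_{\beta_\eta}$. For these $\eta$, we have $X_{\beta_\eta}=X_\beta$ and $(\beta_\eta,u,v)$ is framed.

Let $z\in X_\beta$ with $s(z)\neq0$. We claim that $\beta_\eta(z)\notin\beta_\eta(\Sigma_{\beta_\eta})$ for generic $\eta$. Put $p=(\beta,u)$. The fiber of $\beta_\eta$ through $z$ is the inverse image under $p$ of the line through $p(z)$ with direction $(\eta,1)$. The ramification locus $F$ of the finite map $p$ has dimension at most $m-1$. So for generic $\eta$ this line in $\C^{m+1}$ misses $p(F)\setminus\{p(z)\}$. At a point outside $F$, the kernel of $d\beta_\eta$ has dimension at most one. The finitely many points of $F$ over $p(z)$ are smooth, and $(p,v)$ is an immersion there. At these points $dp$ has a one-dimensional kernel, and its image does not contain $(\eta,1)$ for generic $\eta$. Hence $\ker d\beta_\eta=\ker dp$ there, which proves the claim.

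By the Nullstellensatz, there are $\eta_1,\dots,\eta_l$ in the ball and polynomials $r_i$ in $\beta_{\eta_i}$, vanishing on $\Sigma_{\beta_{\eta_i}}$, which generate the unit ideal of $A_\beta[1/s]$. Choose $N$ satisfying Lemma \ref{lem:shears} for all of them. Write $h=\sum r_i^Nh_i$ with $h_i\in A_\beta[1/s]$, and put $v_j=v+t\sum_{i\leq j}r_i^Nh_i$. For small $t$, all the maps below are framed. Lemmas \ref{lem:frame} and \ref{lem:shears} and Proposition \ref{prop:class} a) give
\[
[\beta,u,v_{j-1}]=[\beta_{\eta_j},u,v_{j-1}]=[\beta_{\eta_j},u,v_j]=[\beta,u,v_j].
\]
Since $v_0=v$ and $v_l=v+th$, this proves the proposition.
\end{proof}

\section{Classification in the compact case}

Fix $M>0$ and a nonempty convex open subset $\cN$ of $C^1(X,\R^n)$ consisting of embeddings with values in $(-M,M)^n$. Every smooth embedding has arbitrarily small neighborhoods of this kind, for a suitable $M$. We shall prove:

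\begin{thm}\label{thm:local}
The set $\cN$ contains algebraic embeddings, and they are all equivalent.
\end{thm}

\subsection{Good maps}

Put $K=[-M,M]^m$. Let $\pi\in\cR^m$ be finite with $\pi(X)\subset K$, and let $T=\pi^{-1}(K)\subset X_\pi$. For $u\in A_\pi$ we consider the compact set
\[
T^-(u)=\{z\in T : u(z)\in(-\infty,M]\}.
\]

\begin{defn}
A regular map $x=(\pi,u,v)$ with values in $(-M,M)^n$ is \emph{good} if $u\in A_\pi$ and $x$ embeds $T^-(u)$.
\end{defn}

By stability, a good map stays good when we add small multiples of elements of $A_\pi$ to $u$ and $v$. Put $p=(\pi,u)$. Let $F_x\subset X_\pi$ be the union of the fibers of $p$ which are not embedded by $x$. It is Zariski closed, because $p$ is finite, and $x$ embeds every set disjoint from it. The map $x$ is good if and only if $F_x\cap T^-(u)=\emptyset$.

We shall modify maps as follows. Let $q\in A_\pi$, and let $J\subset\C$ be compact, convex, invariant under conjugation, and contain $q(X)$. Let $\varphi:\C\to[0,M']$ be continuous, invariant under conjugation, zero near $J$, and equal to $M'$ at distance at least $\eta$ from $J$. By Lemma \ref{lem:runge} there is a real polynomial $b(\pi,q)$ which is close to $\varphi(q)$ on $T$ and $C^1$-small on $K\times J$, hence on $X$. We call it a \emph{bump on $q$} with core $J$, width $\eta$ and \emph{profile} $\varphi(q)$. The height $M'$ is always taken larger than $M$ plus the maximum modulus on $T$ of the function being modified. The accuracy of the approximation is chosen last. Thus, if adding profiles keeps a function out of $(-\infty,M]$ on a compact set, so does adding the bumps.

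\begin{lem}\label{lem:good-frame}
Let $x=(\pi,u,v)$ be good, and let $F\subset X_\pi$ be a Zariski closed subset, defined over $\R$ and disjoint from $T^-(u)$. For generic $e\in\R^m$, write $\pi=(y,w)$ in linear coordinates with $y(e)=0$ and $w(e)=1$. There is a polynomial $b$ in $\pi$, arbitrarily $C^1$-small on $X$, such that $\beta=(y,u+b)$ satisfies:
\[
\pi=O(\beta),\qquad (\beta,w,v)\text{ is framed},\qquad F\cap T_\beta=\emptyset .
\]
\end{lem}

\begin{proof}
We may assume $F\supset F_x$. Since $F$ misses $X$, it has dimension at most $m-1$. So for generic $e$, the map $y:F\to\C^{m-1}$ is finite, and $F'=F\cap y^{-1}(y(K))$ is compact.

Choose a neighborhood $\Omega$ of $K$ in $\C^m$ such that $u\notin(-\infty,M]$ on $F'\cap\pi^{-1}(\Omega)$. Let $\varphi\geq0$ be continuous, invariant under conjugation, zero near $K$, and larger than $M+\max_{F'}|u|$ outside $\Omega$. Then $u+\varphi(\pi)\notin(-\infty,M]$ on $F'$. Lemma \ref{lem:runge}, with $S=\pi(F')$ and $S_0=K$, gives a polynomial $b$ with the same property which is $C^1$-small on $K$.

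Add $\epsilon w^N$ to $b$, with $N$ large and then $\epsilon>0$ small. The preceding properties persist, and $|u+b|\geq|w|$ wherever $|w|$ is large and at least $|y|$. So $\pi=O(\beta)$ and $X_\beta=X_\pi$. Since $\beta(X)\subset y(K)\times[-M,M]$, the set $T_\beta$ misses $F$.
\end{proof}

For a good map we put $\langle\pi,u,v\rangle=[\beta,w,v]$. By Lemma \ref{lem:frame}, this does not depend on $e$ or $b$.

\begin{lem}\label{lem:segments}
The class $\langle\pi,u,v\rangle$ is constant along a segment of good maps in each of the following cases:

a) only $v$ varies;

b) only $u$ varies, and $v\in A_\pi$.
\end{lem}

\begin{proof}
It suffices to prove local constancy. For a), apply Lemma \ref{lem:good-frame} with $F$ the set of poles of the increment, and then Proposition \ref{prop:deform}.

For b), suppose first that $u,v\in A_\pi$ and that both $(\pi,u,v)$ and $(\pi,v,u)$ are good. Apply Lemma \ref{lem:good-frame} to both with the same $e$, obtaining polynomials $b_1,b_2$ in $(y,w)$. By Proposition \ref{prop:class} a) and Lemma \ref{lem:frame},
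\begin{equation}\label{eq:swap}
\langle\pi,u,v\rangle=[(y,u+b_1),v+b_2,w]=[(y,v+b_2),u+b_1,w]=\langle\pi,v,u\rangle .
\end{equation}

Now let $x=(\pi,u,v)$ be good with $v\in A_\pi$. Put $J=[-C,M]$, with $C\geq\max_T|u|$. The compact set $u(F_x\cap T)$ is disjoint from $J$. Let $b$ be a bump on $u$ with core $J$ and with width smaller than the distance between these two sets. Put $v'=v+b$. The maps $(\pi,u,v+sb)$, $0\leq s\leq1$, are good, since they differ from $x$ by polynomial automorphisms fixing $(\pi,u)$. The map $(\pi,v',u)$ is good, since $T^-(v')$ misses $F_x$. All these maps stay good when $u$ is replaced by $u'=u+th$, with $h\in A_\pi$ and $t$ small. By a) and \eqref{eq:swap},
\[
\langle\pi,u',v\rangle=\langle\pi,u',v'\rangle=\langle\pi,v',u'\rangle=\langle\pi,v',u\rangle=\langle\pi,u,v'\rangle=\langle\pi,u,v\rangle.\qedhere
\]
\end{proof}

\subsection{The class of a finite projection}

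\begin{prop}\label{prop:cl}
Let $\pi$ be finite, and let $(\pi,u,v)\in\cN$ with $u,v\in A_\pi$.

a) For every neighborhood $U$ of $X$ in $T$, there is $\rho\in A_\pi$, arbitrarily $C^1$-small on $X$, such that $(\pi,u+\rho,v)$ is good and $T^-(u+\rho)\subset U$.

b) All good maps $(\pi,u',v')\in\cN$ with $u',v'\in A_\pi$ have the same class. We denote it by $\cl(\pi)$.
\end{prop}

\begin{proof}
Consider a segment $x_s=(\pi,u_s,v)$, $0\leq s\leq1$, in $\cN$, with $u_s\in A_\pi$. Let $a=(a_1,\dots,a_k)$ generate $A_\pi$, and put
\[
U_\tau=\{z\in T:|\im a_i(z)|\leq\tau\text{ for all }i\}.
\]
These compact sets form a basis of neighborhoods of $X$ in $T$. Choose $\tau$ such that $U_{2\tau}\subset U$ and every $x_s$ embeds $U_{2\tau}$.

A point $z\in U_{2\tau}$ with $x_s(z)$ real satisfies $x_s(z)=x_s(\bar z)$, so it lies in $X$. By compactness there is $\eta>0$ such that
\begin{equation}\label{eq:eta}
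z\in U_{2\tau},\quad u_s(z)\in\R,\quad \dist(v(z),[-M,M])\leq\eta\quad\Longrightarrow\quad z\in U_{\tau/2}.
\end{equation}
If $x_0$ is good, the same argument allows us to require that \eqref{eq:eta} for $s=0$ holds for all $z\in T^-(u_0)$ as well. We do likewise if $x_1$ is good.

Let $b$ be a bump on $v$ with core $[-M,M]$ and width $\eta$. Let $\sigma$ be a sum of bumps on the $a_i$, of width $\tau$, with cores $\{|\operatorname{Re}\xi|\leq C,\ |\im\xi|\leq\tau\}$, where $C\geq\max_T|a_i|$. Put $\rho=b+\sigma$.

If $u_s$ plus the profiles lies in $(-\infty,M]$ at $z\in T$, then $z$ satisfies the hypotheses of \eqref{eq:eta}. Hence $T^-(u_s+\rho)\subset U_\tau$. On $U_\tau$, we have $|x_s(z)-x_s(z')|\geq c|a(z)-a(z')|$ for some fixed $c>0$. On the other hand, along the fibers of $\pi$ in $U_\tau$, the Lipschitz constant and the differential of $\sigma$ with respect to $a$ are as small as we please, because the cores are convex. So $(\pi,u_s+t\sigma,v)$ embeds $U_\tau$ for $0\leq t\leq1$. Adding $b(\pi,v)$ amounts to applying a polynomial automorphism. Therefore every $(\pi,u_s+\rho,v)$ is good, which proves a).

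Suppose that $x_0$ is good. Then $(\pi,u_0+tb,v)$ is good for $0\leq t\leq1$, since the nonnegative profile of $b$ keeps $u_0$ out of $(-\infty,M]$ on $F_{x_0}\cap T$. The maps $(\pi,u_0+b+t\sigma,v)$ are good too, since $T^-(u_0+b+t\sigma)\subset U_\tau$ by our second requirement on $\eta$. So if $x_0$ and $x_1$ are good, they are joined by five segments of good maps in which only $u$ varies. By Lemma \ref{lem:segments} b), they have the same class.

The class thus depends only on $\pi$ and $v$, and by a) it is defined for all $v$ in a convex subset of $A_\pi$. By stability and Lemma \ref{lem:segments} a), it is locally constant along segments in this subset. This proves b).
\end{proof}

\begin{prop}\label{prop:belongs}
Let $x=(\pi,u,v)\in\cN$ be an algebraic embedding, with $\pi$ finite and $u\in A_\pi$. Suppose that $v\in A_\pi$, or that $1/(v+L)\in A_\pi$ for a constant $L>M$. Then $\cl(\pi)$ is defined and contains $x$.
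\end{prop}

\begin{proof}
Put $q=v$ in the first case and $q=1/(v+L)$ in the second. In both cases $q\in\R[\pi,v]$; in the second this follows from an integral equation for $q$. Let $J$ be the interval of values of $q$ corresponding to $v\in[-M,M]$.

Suppose that $z\in T$, $u(z)\in\R$ and $q(z)\in J$. Then $x(z)$ is a real point of the closure of $x(X)$, and $z\in X$ because $x$ is an algebraic embedding. Hence, if $b$ is a bump on $q$ with core $J$ and small width, $T^-(u+b)$ lies in a neighborhood of $X$ which is embedded by $x$. The map $x'=(\pi,u+b,v)$ differs from $x$ by a polynomial automorphism. It is therefore good, and $x\sim x'\in\langle x'\rangle$ by Proposition \ref{prop:class} b). This settles the first case.

In the second case, $q(T^-(u+b))$ is close to $J=[1/(L+M),1/(L-M)]$. With $\kappa=L-M$, the functions
\[
v_N=-L+\kappa\sum_{i<N}(1-\kappa q)^i\in A_\pi
\]
converge to $v$ uniformly near $T^-(u+b)$. For large $N$, the segment from $x'$ to $(\pi,u+b,v_N)$ consists of good maps in $\cN$. So $\langle x'\rangle=\cl(\pi)$ by Lemma \ref{lem:segments} a).
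\end{proof}

\begin{cor}\label{cor:identify}
Let $(\pi,u,v)\in\cN$, with $\pi$ finite and $u\in A_\pi$. Write $\pi=(y,w)$ in some linear coordinates, and put $\beta=(y,u)$. If $(\beta,w,v)$ is framed, then $[\beta,w,v]=\cl(\pi)$, and this class has a representative in $\cN$.
\end{cor}

\begin{proof}
The class contains $(\pi,u,v^\sharp)$, where $v^\sharp$ is close to $v$ and $1/(v^\sharp+L)\in A_\beta\subset A_\pi$. Apply Proposition \ref{prop:belongs}.
\end{proof}

\subsection{Changing the projection}

\begin{prop}\label{prop:change}
Let $(\pi,u,v)\in\cN$, with $\pi$ finite, $u\in A_\pi$ and $v=O(\pi)$.

a) If $h\in\cR^m$ and $h=O(\pi)$, then $\cl(\pi+th)=\cl(\pi)$ for small $t$.

b) Let $A$ be a model. For generic $e\in\R^m$ the following holds. If $k\in A$ and $\pi=O(\pi+tke)$ for all $t\neq0$, then $\cl(\pi+tke)=\cl(\pi)$ for small $t$.
\end{prop}

\begin{proof}
Let $F\subset X_\pi$ be the set of poles of the generators of $A$; for a), take $F=\emptyset$. It is disjoint from $X$. By Proposition \ref{prop:cl} a) and Lemma \ref{lem:good-frame}, we can modify $u$ slightly so that, with $\pi=(y,w)$ and $\beta=(y,u)$, the map $(\beta,w,v)$ is framed, $\pi=O(\beta)$ and $F\cap T_\beta=\emptyset$. In particular $v=O(\beta)$.

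In b), Proposition \ref{prop:deform}, with the last two coordinates exchanged, gives $[\beta,w+tk,v]=[\beta,w,v]$ for small $t$. By Corollary \ref{cor:identify}, these classes are $\cl(\pi+tke)$ and $\cl(\pi)$.

In a), choose a basis $e_1,\dots,e_m$ of $\R^m$ consisting of vectors close to $e$. Write $h=\sum h_ie_i$, and put $\pi^j=\pi+t\sum_{i\leq j}h_ie_i$. The maps in the segment $[\pi^{j-1},\pi^j]$ have a common projection $y_j$ along $e_j$. The map $\beta_j=(y_j,u)$ satisfies $|\beta_j-\beta|\leq\epsilon(1+|\beta|)$, where $\epsilon$ is as small as we please if the $e_i$ are close enough to $e$ and $t$ is small enough. So $X_{\beta_j}=X_\beta$, $v=O(\beta_j)$, and $T_{\beta_j}$ lies in a small neighborhood of $T_\beta$. By stability, the segment consists of maps which are framed over $\beta_j$. Proposition \ref{prop:deform} and Corollary \ref{cor:identify} give $\cl(\pi^{j-1})=\cl(\pi^j)$.
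\end{proof}

Part b) allows us to raise the order of the poles of $\pi$, thanks to the following lemma.

\begin{lem}\label{lem:dominant}
Let $A=\R[a_1,\dots,a_N]$ be a model, and let $\pi\in A^m$ be given by polynomials of degree less than $D$ in the $a_i$. For generic $e\in\R^m$, and then for a generic form $k$ of degree $D$ in the $a_i$, we have $\pi=O(\pi+tke)$ for all $t\neq0$.
\end{lem}

\begin{proof}
Let $\Gamma\subset\mathbb P^N\times\mathbb P^m$ be the closure of the image of $(a,\pi)$. The part of $\Gamma$ over the hyperplane at infinity of $\mathbb P^m$ has dimension at most $m-1$. So for generic $e$, only finitely many points of $\Gamma$ lie over the direction of $e$. Choose $k$ nonzero at their images in $\mathbb P^N$.

If the estimate failed, there would be a sequence of complex points along which $|\pi|\to\infty$ and $|\pi+tke|=o(|\pi|)$. Along this sequence the direction of $\pi$ tends to that of $e$, and $|k|\leq C|\pi|=o(|a|^D)$. Then $k$ vanishes at one of the chosen points, a contradiction.
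\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $f,g\in\cN$ be algebraic embeddings, and let $\pi_f,\pi_g$ consist of their first $m$ coordinates. After small generic linear changes, we have $f=O(\pi_f)$ and $g=O(\pi_g)$. By Proposition \ref{prop:belongs}, $f\in\cl(\pi_f)$ and $g\in\cl(\pi_g)$.

Let $A=\R[a_1,\dots,a_N]$ be a model whose generators include the coordinates of $f$ and $g$. Apply Lemma \ref{lem:dominant} and Proposition \ref{prop:change} b) to both projections in parallel, $m$ times. At step $j$ we first choose generic vectors $e_j,e_j'$ close to the $j$-th standard basis vector. We then choose one generic form $k_j$ of degree $j+1$, and finally small $t_j,t'_j>0$. The last two coordinates of $f$, respectively $g$, serve as $u$ and $v$ at every step. We obtain
\[
\pi_0=\pi_f+\sum t_jk_je_j,\qquad \pi_1=\pi_g+\sum t_j'k_je_j',
\]
with $f\in\cl(\pi_0)$ and $g\in\cl(\pi_1)$.

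The boundary of $\operatorname{Spec}A$ in $\mathbb P^N$ has dimension at most $m-1$, so we may assume that $k=(k_1,\dots,k_m)$ has no zero on it. Then $|k|\geq c|a|^2$ for large $|a|$. For $0\leq s\leq1$, the vectors $(1-s)t_je_j+st'_je'_j$ form a basis of $\R^m$. Hence $\pi_s=(1-s)\pi_0+s\pi_1$ is finite, and $a$ and $k$ are $O(\pi_s)$. By convexity, $\pi_s$ together with the last two coordinates of $(1-s)f+sg$ is a map in $\cN$. Proposition \ref{prop:change} a) shows that $\cl(\pi_s)$ is locally constant in $s$. So $f\sim g$.

For existence, take any model $\R[a_1,\dots,a_N]$. By the Weierstrass theorem, $\cN$ contains a map $(\pi,u,v)$ which is polynomial in the $a_i$. Adding small generic forms of high degree to $\pi$, we may assume that $a=O(\pi)$. Proposition \ref{prop:cl} a), Lemma \ref{lem:good-frame} and Corollary \ref{cor:identify} then give an algebraic embedding in $\cN$.
\end{proof}

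\begin{proof}[Proof of Theorem A]
The density statement is contained in Theorem \ref{thm:local}. Let $f,g$ be algebraic embeddings with $g=\Phi\circ f$ for a diffeomorphism $\Phi$. Composing with a reflection, we may assume that $\Phi$ preserves orientation. It is then isotopic to the identity, so $f$ and $g$ are joined by a path of smooth embeddings. Cover this path by a finite chain of sets $\cN$. Two consecutive sets meet in a nonempty open set, which contains an algebraic embedding. Hence $f\sim g$. The converse is obvious.
\end{proof}

\subsection{Applications}

\begin{cor}\label{cor:rational}
Let $X,X'\subset\R^n$ be compact nonsingular rational curves with $n\geq3$, or compact nonsingular rational surfaces with $n\geq4$. If a diffeomorphism of $\R^n$ maps $X$ onto $X'$, then so does a birational diffeomorphism.
\end{cor}

\begin{proof}
Every diffeomorphism $X\to X'$ is isotopic to a biregular isomorphism $\psi$. For curves this is clear, as both are isomorphic to $\R\mathbb P^1$. For surfaces, diffeomorphic compact nonsingular rational surfaces are biregularly isomorphic \cite{BH}, and the biregular automorphisms of such a surface are dense in its diffeomorphism group \cite{KM}. By the isotopy extension theorem, $\psi$ is smoothly equivalent to the inclusion of $X$. Apply Theorem A.
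\end{proof}

\begin{cor}
If $2n>3(d+1)$, every algebraic embedding of the unit sphere $S^d$ into $\R^n$ is equivalent to the standard one. For $k\geq2$, there are infinitely many equivalence classes of algebraic embeddings of $S^{4k-1}$ into $\R^{6k}$.
\end{cor}

\begin{proof}
The same statements for smooth embeddings are theorems of Haefliger \cite{Ha1,Ha2}.
\end{proof}

\begin{rem}\label{rem:sharp}
Theorem A fails for $n=d+1$. In \cite[\S3]{DM} one finds rational plane sextics whose singularities are non-real nodes and whose real locus is an oval close to a conic. In a suitable affine chart, such a curve gives an algebraic embedding of the circle into $\R^2$. It is smoothly equivalent to the round circle. As recalled there, no Cremona transformation maps it to a line, and hence none maps it to a conic.
\end{rem}

\section{Lines in three-space}

We now take $X=\R$, so that $\cR\subset\R(t)$. Let $p\in\cR^2$ be birational onto its image $H$, with a pole at $t=\infty$. Denote by $\Sigma(p)\subset\C$ the finite set of parameters mapped to real singular points of $H$. The existence of the conductor gives the following fact.

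\begin{itemize}
\item[$(*)$] If $w\in\R(t)$ has no pole at the parameters mapped to real points of $H$, and vanishes to sufficiently high order on $\Sigma(p)$, then $w$ is regular at every real point of $H$.
\end{itemize}

\subsection{Normal form at infinity}

\begin{lem}\label{lem:ends}
Every algebraic embedding $f:\R\to\R^3$ is equivalent to one of the form $(t,0,0)+\tilde f$, with $\tilde f$ regular on $\R\mathbb P^1$.
\end{lem}

\begin{proof}
Since $f$ is proper, after a generic linear change the pair $p=(f_2,f_3)$ is birational onto its image and has a pole at infinity. Let $w_0$ be a polynomial such that $f_1+w_0-t$ is bounded. Let $Q$ be an even power, of large degree, of a nonconstant real polynomial vanishing on $\Sigma(p)$. For generic $c>0$, the function $w=w_0Q/(Q+c)$ satisfies $(*)$, and $w-w_0$ is bounded on $\R$. By Lemma \ref{lem:move} we may replace $f_1$ by $f_1+w$. We then remove the poles of $f_2$ and $f_3$ at infinity by subtracting polynomials in the new first coordinate.
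\end{proof}

Let $\mathcal E$ be the space of $C^1$ embeddings $t\mapsto ct+\tilde x(t)$, with $c\in\R^3\setminus\{0\}$ and $\tilde x\in C^1(\R\mathbb P^1,\R^3)$. It is open in $\R^3\times C^1(\R\mathbb P^1,\R^3)$. By straightening the ends, its path components are identified with the isotopy classes of long knots, that is, of oriented knots in $S^3$.

\subsection{Removing solitary points}

Let $x^0\in\mathcal E$ be smooth. Choose linear coordinates in which all entries of $c$ are nonzero, and in which the three coordinate projections of $x^0$ to $\R^2$ are immersions whose only self-intersections are finitely many transversal double points. Let $\cN\subset\mathcal E$ be a neighborhood of $x^0$ on which these properties persist, and which is a product of convex open neighborhoods of the three coordinates.

For a regular map $x\in\cN$, call the pair $(x_i,x_j)$ \emph{clean} if it maps no non-real parameter into $\R^2$.

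\begin{lem}\label{lem:exchange}
If two regular maps $x,x'\in\cN$ have a clean pair of coordinates in common, then they are equivalent algebraic embeddings.
\end{lem}

\begin{proof}
Say the pair is $p=(x_1,x_2)$. It is birational onto its image $H$. We have $H(\R)=p(\R)$, and the real singular points of $H$ are ordinary nodes with real branches. Both $x_3$ and $x'_3$ separate the branches at each node, so $x$ and $x'$ are algebraic embeddings. They order the branches in the same way, since the segment $[x,x']$ consists of embeddings. Hence there is a positive polynomial $a$ on $\R^2$ such that $b=x_3'-a(p)x_3$ takes equal values on the two branches at every node. Then $b$ is regular at all real points of $H$, and Lemma \ref{lem:move} applies.
\end{proof}

\begin{lem}\label{lem:clean}
The set $\cN$ contains an algebraic embedding. For every algebraic embedding $x\in\cN$ and all $i\neq j$, there is an equivalent $x'\in\cN$ such that $x'_i=x_i$ and $(x'_i,x'_j)$ is clean.
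\end{lem}

\begin{proof}
We may take $(i,j)=(1,2)$. Let $x\in\cN$ be regular, with $(x_1,x_2)$ birational onto its image. The set $W$ of non-real parameters mapped into $\R^2$ by $(x_1,x_2)$ is finite. Let $\Gamma$ be the closure in $\mathbb P^1(\C)$ of the set of non-real parameters at which $x_1$ is real. It is a semialgebraic set of dimension at most one, meeting $\R\mathbb P^1$ in finitely many points. Let $\Sigma$ be a finite set, invariant under conjugation and disjoint from $W$, which contains $\Gamma\cap\R\mathbb P^1$ and the poles of $x_1$ and $x_2$. On $\Gamma\setminus(W\cup\Sigma)$ the function $\im x_2$ is finite and nonzero.

For $z\in W$ put
\[
w_z=\frac{x_2-x_2(z)+1}{(x_1-x_1(z))^2}.
\]
On $\Gamma$ near $z$, the imaginary parts of $w_z$ and $x_2$ have the same sign. Choose $w\in\R(t)$ which vanishes to order $N$ on $\Sigma$, agrees with $w_z$ to order $N$ at each $z\in W$, and has its other poles outside $\Gamma\cup\R\mathbb P^1$. For large $N$, the \L ojasiewicz inequality gives a constant $C$ such that, on $\Gamma\setminus(W\cup\Sigma)$,
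\[
|w-w_z|\leq C|\im x_2|\ \text{ near each }z\in W,\qquad |w|\leq C|\im x_2|\ \text{ elsewhere}.
\]
So for small $\epsilon>0$, the function $x_2+\epsilon w$ has nonzero imaginary part on $\Gamma\setminus(W\cup\Sigma)$. It has poles on $W$ and agrees with $x_2$ on $\Sigma$. Hence $(x_1,x_2+\epsilon w)$ is clean, and $x'=(x_1,x_2+\epsilon w,x_3)$ lies in $\cN$.

Regular maps are dense in $\cN$, and adding a small generic combination of $1/(1+t^2)$ and $t/(1+t^2)$ to $x_2$ makes $(x_1,x_2)$ birational. So the first assertion follows from Lemma \ref{lem:exchange}.

Suppose now that $x$ is an algebraic embedding. By the primitive element theorem, a small linear change of $(x_2,x_3)$ makes both $(x_1,x_2)$ and $(x_1,x_3)$ birational. No point of $W$ is mapped into $\R^2$ by $(x_1,x_3)$, since $x$ maps no non-real parameter into $\R^3$. We may therefore include $\Sigma(x_1,x_3)$ in $\Sigma$. Then $w$ satisfies $(*)$ for $p=(x_1,x_3)$, and $x\sim x'$ by Lemma \ref{lem:move}.
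\end{proof}

\begin{proof}[Proof of Theorem B]
We first show that two algebraic embeddings $f,g\in\cN$ are equivalent. By Lemma \ref{lem:clean}, we may assume that $(f_2,f_3)$ and $(g_1,g_2)$ are clean. By Lemma \ref{lem:exchange}, $f\sim(g_1,f_2,f_3)$. By Lemma \ref{lem:clean} again, this map is equivalent to some $(g_1,f_2',f_3')\in\cN$ with $(g_1,f_3')$ clean. Two more applications of Lemma \ref{lem:exchange} give
\[
(g_1,f_2',f_3')\sim(g_1,g_2,f_3')\sim g.
\]

Now let $f,g$ be smoothly equivalent algebraic embeddings. By Lemma \ref{lem:ends} we may assume that they lie in $\mathcal E$. After a reflection, the associated oriented knots in $S^3$ correspond under an orientation preserving homeomorphism. They are therefore smoothly isotopic (see \cite{BZ}), and $f$ and $g$ are joined by a path of smooth maps in $\mathcal E$. Cover this path by a finite chain of neighborhoods $\cN$ as above. Consecutive ones have an algebraic embedding in common, by Lemma \ref{lem:clean} applied to a smaller neighborhood. Hence $f\sim g$.
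\end{proof}

Compactness is used throughout Section 3, and Section 4 relies on the line having a single point at infinity. Neither argument covers the following case.

\begin{question}
Let $d\geq2$ and $n\geq d+2$. Is every smoothly unknotted algebraic embedding of $\R^d$ into $\R^n$ equivalent to a linear one?
\end{question}

\end{document}
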